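\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\HH}{\mathrm H}
\newcommand{\B}{\mathrm B}
\newcommand{\bd}{\mathbf d}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\Eal}{E^{\mathrm{al}}}
\newcommand{\Ereg}{E^{\mathrm{reg}}}
\newcommand{\Esing}{E^{\mathrm{sing}}}

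\title{A Kan--Thurston theorem for bounded cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every finite connected complex $K$ with $\HH^1(K;\bR)=0$, there is a countable group whose real bounded cohomology ring is $\HH^*(K;\bR)$ and whose comparison map is an isomorphism in all degrees. We also show that every countable group has the same bounded cohomology ring as a finitely generated simple group, which can be chosen to contain any given countable group. In particular, every integer $n\geq 2$ is the bounded-cohomological dimension of a finitely generated simple group. The main tool is a substitute for HNN extensions that has a Mayer--Vietoris sequence in bounded cohomology.
\end{abstract}
\maketitle

\section*{Introduction}

One of the original reasons for embedding groups into acyclic groups is that such an embedding plays the role of a cone. By gluing these cones together, Kan and Thurston \cite{KT} realised the homology of any connected space by a discrete group; see also Baumslag--Dyer--Heller \cite{BDH}.

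A group is \emph{boundedly acyclic} if its real bounded cohomology vanishes in positive degrees. Cones are available in this setting too. L\"oh \cite{Loeh} embedded every group into one that is both acyclic and boundedly acyclic. By work of Wu--Wu--Zhao--Zhou \cite{WWZZ} and Palmer--Wu \cite{PW}, labelled Thompson groups achieve this while preserving type $F_n$, and this can now be combined with the higher Higman embedding theorems of \cite{BM26,OAI}.

The gluing step, however, breaks down. Amalgams and HNN extensions have no Mayer--Vietoris sequence in bounded cohomology: $\bZ$ is boundedly acyclic, whereas $\HH^2_b(\bZ*\bZ)$ is infinite-dimensional. Accordingly, very few non-trivial bounded cohomology rings have been determined. The basic examples are $\mathrm{Homeo}^+(S^1)$ \cite{MN} and Thompson's group $T$ and its powers \cite{FLM,Monod}, which give polynomial rings on classes of degree two. There are also finitely presented groups whose bounded cohomology is infinite-dimensional in every degree at least two \cite{FLM2}. This leaves the following question.

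\begin{ques}\label{ques}
Is there a Kan--Thurston theorem for bounded cohomology? Which graded algebras occur as $\HH_b^*(G;\bR)$?
\end{ques}

\subsection*{Realising finite complexes.}
Every group has $\HH^1_b(G;\bR)=0$. We prove that, for finite complexes, this is the only obstruction.

\begin{athm}[Theorem \ref{thm:KT}]\label{A}
Let $K$ be a finite connected simplicial complex with $\HH^1(K;\bR)=0$. There is a countable group $G$ with isomorphisms of graded algebras
\[
\HH^*_b(G;\bR)\xrightarrow{\ \cong\ }\HH^*(G;\bR)\cong \HH^*(K;\bR),
\]
the first of which is the comparison map. The second is induced by a zigzag of rational homology equivalences between $\B G$ and $K$.
\end{athm}

The proof rests on a new gluing operation, which applies to arbitrary countable groups.

\begin{athm}[Corollary \ref{cor:MV}]\label{Bthm}
For any homomorphisms $\phi_0,\phi_1\colon H\to Q$ of countable groups, there is a countable group $G$ with an exact sequence
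\[
\cdots\to \HH^n_b(G;\bR)\to \HH^n_b(Q;\bR)\xrightarrow{\phi_0^*-\phi_1^*}\HH^n_b(H;\bR)\to \HH^{n+1}_b(G;\bR)\to\cdots\qquad(n\geq1),
\]
and likewise in ordinary real cohomology.
\end{athm}

Taking $Q$ trivial gives a suspension: the bounded cohomology of any countable group can be shifted up by one degree.

\subsection*{Finitely generated simple groups.}
Our last theorem shows that finite generation and simplicity impose no further restriction on bounded cohomology.

\begin{athm}[Theorem \ref{thm:simple}]\label{C}
For any countable groups $Q$ and $\Lambda$, there is a finitely generated simple group $P$ containing $\Lambda$ such that $\HH^*_b(P;\bR)\cong \HH^*_b(Q;\bR)$ as graded algebras.
\end{athm}

Every finite-dimensional graded-commutative $\bQ$-algebra $A$ with $A^0=\bQ$ and $A^1=0$ is the rational cohomology of a finite simply connected complex \cite{Quillen,Sullivan}. Theorems \ref{A} and \ref{C} therefore answer Question \ref{ques} for all finite-dimensional algebras defined over $\bQ$.

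\begin{cor}
For every such algebra $A$, every countable group embeds into a finitely generated simple group $P$ with $\HH^*_b(P;\bR)\cong A\otimes\bR$.
\end{cor}

The \emph{bounded-cohomological dimension} of $G$ is the supremum of the degrees $n$ with $\HH^n_b(G;\bR)\neq0$. L\"oh \cite{Loeh} constructed many groups for which it is $0$ or $\infty$. We know of no earlier example where it was shown to take another value. Wedges of spheres give the following.

\begin{cor}
For every eventually zero sequence $d_2,d_3,\ldots$ of non-negative integers, there is a finitely generated simple group $P$ with $\dim\HH^n_b(P;\bR)=d_n$ for all $n\geq2$. In particular, every integer $n\geq2$ occurs as a bounded-cohomological dimension.
\end{cor}

\begin{rem}
Unlike the classical theorem, Theorem \ref{A} says nothing about torsion in homology. In Theorem \ref{C} we do not control the ordinary cohomology of $P$. We do not know whether the groups in the two corollaries can be chosen to be finitely presented.
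\end{rem}

\subsection*{Strategy and outline.}
The unwanted bounded classes of an amalgam come from counting patterns along long arcs of the Bass--Serre tree. We replace this tree by a dense tree in which all arcs look alike. It carries a $Q$-bundle that is flat along arcs but may have curvature at branch points. Its automorphism group behaves, in both cohomology theories, like $\B Q$ with a piece attached, and the curvature provides the attaching map.

For trivial $Q$, these groups are versions of the kaleidoscopic groups of Duchesne--Monod--Wesolek \cite{DMW}, who also studied their classes of degree two. Our calculation draws on the aligned chains of Bucher--Monod \cite{BuMo} and on the use of barycentres in \cite{BBF}. For stabilisers we use the fat points of Monod--Nariman \cite{MN} and the posets of sequences of Fournier-Facio--Monod--Nariman \cite{FMN}.

Background is collected in \S\ref{s:pre}. In \S\ref{s:trees} we construct the trees and calculate the cohomology of their automorphism groups. Theorems \ref{A} and \ref{Bthm} are proved in \S\ref{s:glue}, and Theorem \ref{C} in \S\ref{s:simple}.

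\section{A short review of uniform equivalences}\label{s:pre}

All cohomology has trivial real coefficients. For a simplicial set $X$, we write $\HH^*_b(X)$ for the cohomology of its bounded simplicial cochains; see \cite{KS}. The comparison map $\HH^*_b(X)\to\HH^*(X)$ is a natural ring homomorphism. It is an isomorphism if $X$ has finitely many simplices in each degree. Thus $\HH^*_b(X)$ is in general not the singular bounded cohomology of $|X|$.

We regard a simplicial complex as the simplicial set of all tuples of vertices that span a simplex, repetitions being allowed. Let $\Delta S$ be the full simplex on a set $S$, and let $\Delta^{(1)}S$ consist of the tuples with at most two distinct entries. If $G$ acts on $X$, put $X_{hG}=G\backslash(\Delta G\times X)$. When $X$ is a point this is $\B G$, and $\HH^*_b(\B G)=\HH^*_b(G)$. A simplex $[g_0,\dots,g_n]$ of $\B G$ is the same thing as the cocycle $(g_i^{-1}g_j)_{i,j}$. We write $\Cyl(Y\leftarrow A\to X)$ for a double mapping cylinder.

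\begin{defn}
A simplicial map is a \emph{bounded equivalence} if it induces an isomorphism on $\HH^*_b$, and a \emph{uniform equivalence} if it also induces an isomorphism on $\HH^*$. We call $X$ \emph{uniformly acyclic} if $X\to *$ is a uniform equivalence. These terms apply to groups through $\B$. For diagrams of simplicial sets, $X\sim Y$ means that $X$ and $Y$ are joined by a zigzag of natural uniform equivalences.
\end{defn}

\begin{lem}[cf.\ {\cite[Theorem 2.8]{MM}}]\label{lem:MM}
Give rational chains the $\ell^1$-norm. A simplicial map is a uniform equivalence if and only if there are constants $c_n$ such that every $n$-cycle $z$ in its algebraic mapping cone bounds a chain of norm at most $c_n|z|$.
\end{lem}
\begin{proof}
Given such constants, the cone is exact. A bounded cocycle $\alpha$ defines a bounded functional $\partial c\mapsto\alpha(c)$ on the boundaries, and a Hahn--Banach extension of it is a bounded primitive of $\alpha$.

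Conversely, for a uniform equivalence both the cone and its bounded dual are exact. By Hahn--Banach, the infimal norm of a filling of $z=\partial c$ equals $\alpha(c)$ for a cocycle $\alpha$ of norm at most $1$. By the open mapping theorem $\alpha=\delta\beta$, with $\|\beta\|$ bounded in terms of $n$ only. Finally, $\alpha(c)=\beta(z)$.
\end{proof}

The following facts are standard; compare \cite{KS,MR}.

\begin{lem}\label{lem:formal}
The following hold, and remain true with ``bounded'' in place of ``uniform'' throughout.
\begin{enumerate}
\item A termwise uniform equivalence of diagrams $Y\leftarrow A\to X$ induces a uniform equivalence of double mapping cylinders. If one of the two arrows is injective, the projection from the cylinder to the pushout is a uniform equivalence.
\item If a $G$-map $X\to Y$ is a uniform equivalence, then so is $X_{hG}\to Y_{hG}$.
\item Let $X\to Y$ be equivariant along $G\to G'$. Suppose that it induces a bijection on orbits of $n$-simplices and a uniform equivalence $\bigsqcup_x\B G_x\to\bigsqcup_y\B G'_y$ for each $n$, where $x,y$ run over corresponding orbit representatives. Then $X_{hG}\to Y_{hG'}$ is a uniform equivalence.
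\item Let $G_a\to Q_a$ be a family of surjections whose kernels are all retracts of a single uniformly acyclic group. Then $\bigsqcup\B G_a\to\bigsqcup\B Q_a$ is a uniform equivalence.
\end{enumerate}
\end{lem}
\begin{proof}
Simplicial homotopies give bounded chain homotopies. Extension by zero shows that a pushout along an injection has a Mayer--Vietoris sequence in both theories. This gives (1).

The Eilenberg--Zilber maps and homotopies are bounded in each degree. Hence, by the spectral sequence of a double complex, a levelwise equivalence of bisimplicial sets is an equivalence on diagonals. Apply this to $G\backslash(G^{m+1}\times X_n)$. Fixing $n$ gives (3). Fixing $m$ gives (2), since a disjoint union of copies of one equivalence is an equivalence, by the open mapping theorem.

For (4), let $N_a$ be the kernel and let $Y_a=N_a\backslash\Delta G_a\simeq\B N_a$. Then $(Y_a)_{hQ_a}\simeq\B G_a$. Bounded cocycles of a given positive degree on the $Y_a$ have primitives with a norm bound independent of $a$. So $\bigsqcup Q_a^m\times Y_a\to\bigsqcup Q_a^m$ is an equivalence for each $m$, and we conclude as before.
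\end{proof}

In particular, uniformly acyclic groups are closed under extensions.

Our constructions first produce uncountable groups. We pass to countable subgroups by closing up under the choice of fillings and other witnesses. A convenient way to do this is to intersect with a countable elementary submodel $\fM$ of a sufficiently large level of the cumulative hierarchy. \emph{We always choose $\fM$ to contain the objects under discussion.} Countable sets belonging to $\fM$ are subsets of $\fM$, and $\B G\cap\fM=\B(G\cap\fM)$.

\begin{lem}\label{lem:countable}
If $X\to Y$ is a uniform equivalence belonging to $\fM$, then $X\cap\fM\to Y\cap\fM$ is a uniform equivalence.
\end{lem}
\begin{proof}
Take integer constants in Lemma \ref{lem:MM}. A cycle for the restricted map belongs to $\fM$. By elementarity it has a filling in $\fM$ satisfying the same bound, and the finitely many simplices of this filling lie in $\fM$.
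\end{proof}

\subsection{Criteria for acyclicity.}
A group $G$ is \emph{binate}, or pseudo-mitotic, if for each finitely generated $F\leq G$ there are $\tau\in G$ and a homomorphism $\psi\colon F\to G$, whose image commutes with $F$, such that $\tau^{-1}\psi(g)\tau=g\psi(g)$ for all $g\in F$. It has \emph{commuting $\bZ$-conjugates} if for each such $F$ there is $\tau\in G$ with $[F,\tau^kF\tau^{-k}]=1$ for all $k\geq1$. The first property passes to direct products and the second to direct sums.

\begin{thm}\label{thm:known}
\begin{enumerate}
\item Amenable groups are boundedly acyclic \textup{(see \cite{Frigerio})}. Hence locally finite groups are uniformly acyclic.
\item Binate groups are acyclic \cite{Berrick} and boundedly acyclic \cite{FLM}, hence uniformly acyclic. Every countable group embeds into a countably infinite binate group \cite{Berrick}.
\item Groups with commuting $\bZ$-conjugates are boundedly acyclic \cite[Theorem 1.3]{CFLM}.
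\end{enumerate}
\end{thm}

We also need the criterion of \cite[\S2]{FMN} for countably many sequences at once. The argument is theirs. Let $I$ be a countable set. Order the injections $\xi\colon I\times\bN\to X$ by writing $\xi'\leq\xi$ if each row $\xi'(i,-)$ is a subsequence of $\xi(i,-)$. Call a non-empty, downward closed set $\cX$ of injections \emph{mergeable} if, for every finite $F\subseteq\cX$, there are $\eta\in\cX$ and an order-preserving map $\beta\colon F\to\cX$ with $\xi\geq\beta(\xi)\leq\eta$ for all $\xi\in F$.

For infinite $X$, the set of all injections is mergeable. Indeed, choose the entries of $\eta$ one at a time, taking the entries of its $i$th row cyclically from the $i$th rows of the members of $F$. Choose each entry to be new, and so late that it follows the earlier entries of its row in any member of $F$ whose $i$th row contains both. Let $\beta(\xi)$ consist of the entries taken from members $\xi'\leq\xi$.

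\begin{lem}\label{lem:seq}
Let $N$ act on $X$, and let $\cX$ be a mergeable set consisting of a single $N$-orbit with uniformly acyclic stabilisers. Then $N$ is uniformly acyclic.
\end{lem}
\begin{proof}
Identify $\cX$ with its nerve. The two prism homotopies given by $\xi\geq\beta(\xi)\leq\eta$ show that $\cX$ is uniformly acyclic, by Lemma \ref{lem:MM}. The quotient $N\backslash\cX$ is the nerve $Y$ of the $I$th power of the monoid of increasing injections $\bN\to\bN$. The stabiliser of a chain is that of its largest element. Thus $\B N\leftarrow\cX_{hN}\to Y$ are uniform equivalences by Lemma \ref{lem:formal}.

The same applies to the group $\Sigma$ of countably supported permutations of $\bR$, acting on all injections $I\times\bN\to\bR$. This group is binate, and the stabilisers are isomorphic to it. Hence $\B N\sim Y\sim\B\Sigma\sim *$.
\end{proof}

\section{Cohomology of groups acting on trees with holonomy}\label{s:trees}

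\subsection{The trees and their automorphisms.}

\begin{defn}
A \emph{datum} $\bd=(Q,\Gamma,S)$ consists of a countable group $Q$ and a group $\Gamma$ acting on a countable set $S$, together with homomorphisms $\rho_s\colon\Gamma\to Q$ and elements $t(s,s')\in Q$ for $s,s'\in S$. We require that $\rho_{\gamma s}=\rho_s$, that $t(s,s)=1$, and that
\begin{equation}\label{eq:t}
t(s',s)=t(s,s')^{-1},\qquad t(\gamma s,\gamma s')=\rho_s(\gamma)\,t(s,s')\,\rho_{s'}(\gamma)^{-1}.
\end{equation}
A \emph{subdatum} $\bd'=(Q',\Gamma',S')$ consists of subgroups $Q'\leq Q$ and $\Gamma'\leq\Gamma$ and a $\Gamma'$-invariant subset $S'\subseteq S$, such that $\rho_s(\Gamma')\leq Q'$ and $t(s,s')\in Q'$ for all $s,s'\in S'$.
\end{defn}

Subdata serve to make the construction functorial. On a first reading one may take $\bd'=\bd$.

\subsubsection*{The tree.}
Let $\Theta=\{*\}\sqcup\{(q,s,s')\in Q\times S\times S\mid s\neq s'\}$. A \emph{$\Theta$-line} is a countable dense linear order without endpoints, coloured by $\Theta$ so that each colour is dense. By back-and-forth, there is exactly one up to isomorphism. Points of colour $*$ are \emph{regular} and the others are \emph{singular}.

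Start with a $\Theta$-line $J$. At each point $u$ of colour $(q,s,s')$, label the direction to the left by $s$ and the direction to the right by $s'$. For each $r\in S\smallsetminus\{s,s'\}$, attach a new copy of $J$ to $u$ by its left end, and label this direction by $r$. Repeat this on the new copies, and so on. Let $D$ be the union of all these copies of $J$, which we call its \emph{lines}.

Any two points of $D$ are joined by an arc $[x,y]$, made of finitely many pieces of lines, and any three points have a median. The \emph{branches} at $x$ are the classes of $D\smallsetminus\{x\}$ under the equivalence relation $x\notin[y,z]$. A regular point has two branches. The branches at a singular point $u$ are labelled bijectively by $S$, and $\pi_u(y)$ denotes the label of the branch containing $y$.

\subsubsection*{Holonomy.}
For singular $u$ of colour $(q,s,s')$, put $t_u(x,y)=t(\pi_u(x),\pi_u(y))$. Let $a_u(y)$ be $q$ if $\pi_u(y)=s$, let it be $q\,t(s,s')$ if $\pi_u(y)=s'$, and let it be $1$ otherwise. For regular $u$, put $t_u=a_u=1$. Define $h(x,x)=1$ and, for $x\neq y$,
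\[
h(x,y)=a_x(y)^{-1}\Bigl(\prod_{u\in(x,y)}a_u(x)\,t_u(x,y)\,a_u(y)^{-1}\Bigr)a_y(x)\in Q.
\]
The product is ordered from $x$ to $y$. It is finite, since a factor is trivial unless the arc changes line at $u$. We have
\begin{equation}\label{eq:h}
h(y,x)=h(x,y)^{-1},\qquad h(x,y)=h(x,u)\,t_u(x,y)\,h(u,y)\quad\text{for }u\in(x,y).
\end{equation}

The \emph{arc colour} of a singular point $u\in(x,y)$, seen from $x$, is $(h(x,u),\pi_u(x),\pi_u(y))$. Regular points have arc colour $*$. On a piece of a line, a point of colour $(q,s,s')$ has arc colour $(kq,s,s')$ or $(kq\,t(s,s'),s',s)$, according to the direction of travel, where $k$ is constant on the piece. Therefore \emph{every non-empty open arc is a $\Theta$-line for its arc colouring}.

\subsubsection*{Automorphisms.}
An \emph{automorphism} of $D$ is a bijection $g$ preserving arcs and the set of regular points, together with \emph{gauges} $g_x\in Q$ at the regular points and $g_u\in\Gamma$ at the singular points, such that
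\begin{equation}\label{eq:aut}
\pi_{gu}(gy)=g_u\pi_u(y),\qquad h(gx,gy)=g_{x,y}\,h(x,y)\,g_{y,x}^{-1}.
\end{equation}
Here $g_{x,y}$ means $g_x$ if $x$ is regular, and $\rho_{\pi_x(y)}(g_x)$ if $x$ is singular. Composition is given by $(gg')_x=g_{g'x}\,g'_x$.

Suppose that the first condition in \eqref{eq:aut} holds and that $u\in(x,y)$. By \eqref{eq:t} and \eqref{eq:h}, if the second condition holds for two of the pairs $(x,u)$, $(u,y)$, $(x,y)$, then it holds for the third. Taking medians, we see that it suffices to check it for one fixed $x$. This lets us build automorphisms piece by piece, even from infinitely many pieces.

Now let $\bd'$ be a subdatum. A colour $(q,s,s')$ is \emph{active} if $q\in Q'$ and $s,s'\in S'$. Let $D'\subseteq D$ be obtained from $J$ by attaching, at each stage, only the lines at points of active colour and in directions belonging to $S'$. An \emph{active point} is a point of $D'$ of active colour. Arcs in $D'$ change line only at active points. The formulas above therefore give:
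\begin{itemize}
\item[$(\dagger)$] If $x,y\in D'$ are regular or active, then $h(x,y)\in Q'$, and a point of $(x,y)$ is active if and only if its arc colour is active.
\end{itemize}

\begin{defn}\label{def:G}
Let $G(\bd')$ be the group of automorphisms $g$ that preserve $D'$, preserve the set of active points, permute the lines outside $D'$, and have the following gauges: $g_x\in Q'$ at regular points of $D'$, $g_u\in\Gamma'$ at active points, and $g_u=1$ at all other singular points.
\end{defn}

\begin{lem}\label{lem:mono}
If $\bd''$ is a subdatum of $\bd'$, then $G(\bd'')\leq G(\bd')$.
\end{lem}
\begin{proof}
Let $g\in G(\bd'')$ and fix a regular point $o\in J$. Suppose that $u$ is $\bd'$-active and that $gu\in D'$. We claim that $gu$ is $\bd'$-active. This is clear if $u$ is $\bd''$-active. Otherwise $g_u=1$, and $g$ takes the two directions of the line of $u$ to those of the line of $gu$. The arc colour of $gu$ seen from $go$ is then obtained from that of $u$ seen from $o$ by multiplying its first entry by $g_o\in Q'$. The claim follows from $(\dagger)$.

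A line of $D'$ outside $D''$ is attached at a $\bd'$-active point $u$ in a direction $r\in S'$. Its image is the line attached at $gu$ in the direction $g_ur\in S'$. By induction on the stage at which a line is attached, $g$ maps $D'$ into $D'$ and active points to active points. The same holds for $g^{-1}$. For regular $x\in D'$ we get $g_x=h(go,gx)^{-1}g_o\,h(o,x)\in Q'$. The remaining conditions are immediate.
\end{proof}

\subsection{Orbits and stabilisers.}
Fix $\bd'$ and write $G=G(\bd')$. A \emph{ray} from $x$ is a non-empty increasing union $\ell$ of arcs $(x,y)$. The \emph{region} with \emph{root} $x$ and \emph{spine} $\ell$ is the union of $\ell$ and of all branches at points of $\ell$ that miss $\ell$. We call these its \emph{side branches}. If $\ell=(x,y)$, the region is the \emph{tube} $T(x,y)$. A region is \emph{inner} if $\ell\subseteq D'$ and $x$ is regular or active. It is \emph{outer} if $\ell$ runs to the right along a line outside $D'$.

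Every branch at a regular or active point of $D'$ is a region. If it misses $D'$, its spine is the attached line. Otherwise we may take as spine any maximal ray in its intersection with $D'$, and this can be chosen to pass through any given point of the intersection.

An \emph{isomorphism with twist $k$} between regions $R,R'$ with roots $x,x'$ is a bijection $R\cup\{x\}\to R'\cup\{x'\}$ taking $x$ to $x'$, with gauges on $R$, that satisfies the conditions defining $G$ when we set $g_{x,y}=k$.

\begin{lem}\label{lem:regions}
Any two inner regions are isomorphic with any twist $k\in Q'$, and any two outer regions are isomorphic with any twist $k\in Q$. The isomorphism can be chosen to take spine to spine.
\end{lem}
\begin{proof}
Both spines are $\Theta$-lines for their arc colourings. Choose an order isomorphism $g$ between them that multiplies the first entry of each colour by $k$ on the left. Put $g_u=1$ at singular points and $g_z=h(x',gz)^{-1}k\,h(x,z)$ at regular points. Then \eqref{eq:aut} holds along the spine. In the inner case, $(\dagger)$ shows that $g$ matches the active points and that $g_z\in Q'$.

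Side branches at $u$ and $gu$ with the same label are both inner or both outer. Treat each such pair in the same way, with twist $1$, and continue recursively. To exhaust the regions, fix an enumeration of $D'$ and choose the spine of each inner side branch to pass through the first point of $D'$ that the branch contains. Every point of either region is then reached after finitely many steps.
\end{proof}

Cutting $D$ into tubes and branches and applying the lemma to each of them gives the following.

\begin{lem}\label{lem:trans}
\begin{enumerate}
\item Let $x_0,\dots,x_n$ and $y_0,\dots,y_n$ be sequences of distinct regular points of $D'$, each lying in the given order on an arc, and let $k\in Q'$. There is $g\in G$ with $gx_i=y_i$ and $g_{x_0}=k$. If $n=0$, the bijection between the branches can also be prescribed.
\item For active points $u,v$ and $\gamma\in\Gamma'$, there is $g\in G$ with $gu=v$ and $g_u=\gamma$.
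\end{enumerate}
\end{lem}
\begin{proof}
In (1), use the twist $h(y_0,y_i)^{-1}k\,h(x_0,x_i)$ at $x_i$. In (2), map the branch labelled $s$ to the branch labelled $\gamma s$ with twist $\rho_s(\gamma)$.
\end{proof}

For a region $R$, let $N(R)\leq G$ consist of the elements that fix every point outside $R$ and have trivial gauge there.

\begin{prop}\label{prop:N}
Let $(R_j)$ be a countable family of regions, each of which is a branch at a regular or active point of $D'$, or a tube between regular points of $D'$. Then $N=\prod_jN(R_j)$ is uniformly acyclic.
\end{prop}
\begin{proof}
We apply Lemma \ref{lem:seq}. Consider one of the regions $R$, with root $x$. Call it \emph{bushy} if it is an inner branch and $|S'|\geq3$. In that case its \emph{cut points} are the regular points of $R\cap D'$, and it has one \emph{end}, at $x$. In all other cases $N(R)$ preserves the spine. The cut points are then the regular points of the spine, and the ends are the two ends of the spine.

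Consider subregions rooted at cut points $z,z'$ and pointing away from $x$. Call an isomorphism between them \emph{untwisted} if its twist is $h(x,z')^{-1}h(x,z)$. This is the twist that an element of $N(R)$ induces. Fix a cut point $z_*$. A \emph{fat point} is a germ at $z_*$ of untwisted, spine-preserving isomorphisms between tubes bounded by cut points, where $z_*$ lies on the spine of the source. Germs include the gauges. The image of $z_*$ is the \emph{base} of the fat point.

Let $I$ be the set of ends of all the $R_j$. An element of $\cX$ assigns to each end a sequence of fat points whose bases tend strictly monotonically to that end. When a region has two ends, we require the bases of the sequence tending to the root to precede those of the other sequence. This set is downward closed and $N$-invariant. Two sequences tending to the same end eventually lie on a common ray. So the procedure described before Lemma \ref{lem:seq} produces an element $\eta$ of $\cX$, provided that the entries are chosen late enough. Thus $\cX$ is mergeable.

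Given two elements of $\cX$, represent the germs carrying one to the other on tubes so small that their closures are pairwise disjoint, in both source and target. The gaps are tubes, together with one branch in each bushy region. Lemma \ref{lem:regions} provides untwisted isomorphisms between corresponding gaps. Hence $N$ is transitive on $\cX$.

The bases of an element of $\cX$ cut the regions into pieces $U$, each of which is a tube or a bushy branch. Its stabiliser is $\prod_UN_c(U)$, where $N_c(U)\leq N(U)$ consists of the elements that are trivial on a tube around each point bounding $U$. By Theorem \ref{thm:known}, it remains to show that $N_c(U)$ is binate.

Let $F\leq N_c(U)$ be finitely generated. If $U$ is a tube, then $F\leq N(T(a,b))$ for two cut points $a,b$ on its spine. If $U$ is a branch, then $F$ is supported in a smaller branch. Choose an active point between the roots of these two branches. As $|S'|\geq3$, some tube $T(a,b)$ with $a,b\in U\cap D'$ regular passes through this point and contains the smaller branch in one of its side branches. So again $F\leq N(T(a,b))$.

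In either case, Lemma \ref{lem:regions} gives $\tau\in N_c(U)$, supported in a slightly longer tube, with $\tau a=b$. The tubes $\tau^kT(a,b)$ are pairwise disjoint. Thus $\psi(g)=\prod_{k\geq1}\tau^kg\tau^{-k}$ defines a homomorphism $F\to N_c(U)$, whose image commutes with $F$, and $\tau^{-1}\psi(g)\tau=g\psi(g)$.
\end{proof}

Put $G_J=G(Q',1,\emptyset)\leq G$. Since $h(x,y)=1$ for regular $x,y\in J$, an element of $G_J$ has the same gauge at all regular points of $J$. This defines a homomorphism $G_J\to Q'$.

\begin{cor}\label{cor:stab}
The following homomorphisms are surjective with uniformly acyclic kernel:
\begin{enumerate}
\item $G_{x_0,\dots,x_n}\to Q'$, $g\mapsto g_{x_0}$, for regular points $x_0,\dots,x_n\in D'$ lying on an arc;
\item $G_u\to\Gamma'$, $g\mapsto g_u$, for an active point $u$;
\item $G_J\to Q'$, and its restriction to the subgroup preserving the orientation of $J$.
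\end{enumerate}
\end{cor}
\begin{proof}
Surjectivity follows from Lemma \ref{lem:trans}. Each kernel has a subgroup of index at most two that is a product as in Proposition \ref{prop:N}. For (3), use that $J$ is isomorphic, as a coloured order, to one of its half-lines.
\end{proof}

\subsection{The calculation.}
Put $A(\bd')=(\Delta^{(1)}S')_{h\Gamma'}$. By \eqref{eq:t}, the formula
\[
[\gamma_0,\dots,\gamma_n;s_0,\dots,s_n]\longmapsto\bigl(\rho_{s_i}(\gamma_i)^{-1}\,t(s_i,s_j)\,\rho_{s_j}(\gamma_j)\bigr)_{i,j}
\]
defines a map $A(\bd')\to\B Q'$. The right-hand side is a cocycle because the $s_i$ take at most two values. Form the pushout
\[
Z(\bd')=\B Q'\cup_{A(\bd')}(\Delta S')_{h\Gamma'}.
\]

\begin{thm}\label{thm:tree}
We have $\B G(\bd')\sim Z(\bd')$, naturally with respect to inclusions of subdata of $\bd$.
\end{thm}
\begin{proof}
A \emph{port} is a regular point of $D'$, or a pair $(u,s)$ with $u$ active and $s\in S'$. We think of $(u,s)$ as an extra point inserted immediately next to $u$ in the branch labelled $s$. A set of ports is \emph{aligned} if it lies on an arc of this enlarged tree.

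Let $\Eal$ be the simplicial complex of finite aligned sets of ports, and let $\Ereg$ be its full subcomplex on the regular points. Let $\Esing$ be the disjoint union, over all active $u$, of the full simplices on $\{u\}\times S'$. Put $E=\Eal\cup\Esing$. Note that $\Eal\cap\Esing$ is the $1$-skeleton of $\Esing$. The group $G$ acts by $g(u,s)=(gu,g_us)$, and we put $g_{(u,s)}=\rho_s(g_u)$.

Extend $h$ to ports as follows. Put $h((u,s),(u,s'))=t(s,s')$. For ports $e,e'$ over distinct points $x,x'$, multiply $h(x,x')$ on the left by $t(s,\pi_x(x'))$ if $e=(x,s)$, and on the right by $t(\pi_{x'}(x),s')$ if $e'=(x',s')$. Then $h$ takes values in $Q'$ and satisfies $h(ge,ge')=g_e\,h(e,e')\,g_{e'}^{-1}$. By \eqref{eq:h}, it is a cocycle on every aligned set. We obtain simplicial maps
\begin{align*}
\Eal_{hG}&\to\B Q', & [g_i;e_i]_i&\mapsto\bigl((g_i^{-1})_{e_i}\,h(e_i,e_j)\,((g_j^{-1})_{e_j})^{-1}\bigr)_{i,j},\\
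\Esing_{hG}&\to(\Delta S')_{h\Gamma'}, & [g_i;(u,s_i)]_i&\mapsto\bigl[((g_i^{-1})_u)^{-1};s_i\bigr]_i .
\end{align*}
They glue to a map $E_{hG}\to Z(\bd')$. The zigzag $\B G\leftarrow E_{hG}\to Z(\bd')$ is natural in $\bd'$, and we show that both arrows are uniform equivalences.

\textbf{1.} \emph{The complex $E$ is uniformly acyclic.}
Let $F$ be a non-empty finite set of ports. Whenever $F$ meets at least three branches at a point $u$, add the ports $(u,s)$ corresponding to these branches. The resulting \emph{closure} $\bar F$ is monotone in $F$ and has at most $4|F|$ elements.

We claim that the full subcomplex of $E$ on a closed set is contractible. Consider the finite tree spanned by the set, whose vertices are the elements of the set and the branch points. The neighbours of a branch point $u$ are ports over $u$. We look for a leaf $e$ and another port $e'$ such that adding $e'$ to any simplex containing $e$ gives a simplex. Deleting $e$ then preserves both the homotopy type and closedness, so the claim follows by induction.

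If a leaf $e$ is adjacent to a port, let $e'$ be that port. Otherwise, unless the set is a single point, all leaves are adjacent to branch points. Take an outermost branch point. All of its neighbours, except possibly one, are leaves. Let $e'$ be the exceptional neighbour (or any neighbour if there is none), and let $e$ be another neighbour. This proves the claim.

Fix a port $o$. By acyclic carriers, the augmented chain complex of $E$ has a contraction whose value on a simplex $\sigma$ is supported on the closure of $\sigma\cup\{o\}$. In each degree only finitely many isomorphism types of carriers occur. So the contraction can be chosen, inductively, to be bounded in each degree. This proves step 1. By Lemma \ref{lem:formal}(2), the map $E_{hG}\to\B G$ is a uniform equivalence.

\textbf{2.} \emph{The inclusion $\Ereg\subseteq\Eal$ is a uniform equivalence.}
Let $F$ be a finite set of ports. For $(u,s)\in F$, choose a regular point $r(u,s)\in D'$ in the branch labelled $s$, lying in $(u,x)$ for every point $x$ of that branch that underlies a port of $F$. Let $r$ fix regular points. If $\sigma\subseteq F$ is aligned, then so is $\sigma\cup r(\sigma)$. The prism homotopy between the inclusion and $r$ preserves $\Ereg$. It therefore fills each relative $n$-cycle $z$ supported on $F$ by a chain of norm at most $(n+1)|z|$.

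\textbf{3.} \emph{The map $\Eal_{hG}\to\B Q'$ is a uniform equivalence.}
Let $E_J$ be the full simplex on the regular points of $J$. By Lemma \ref{lem:trans}, the $G_J$-orbits of $n$-simplices of $E_J$ and the $G$-orbits of $n$-simplices of $\Ereg$ are both classified by the weak orders on $\{0,\dots,n\}$ up to reversal. There are finitely many of these. The inclusions of stabilisers are uniform equivalences by Corollary \ref{cor:stab}(1). Hence, in
\[
(E_J)_{hG_J}\to\Ereg_{hG}\to\Eal_{hG}\to\B Q',
\]
the first map is a uniform equivalence by Lemma \ref{lem:formal}(3), and the second is one by step 2. The composite equals $(E_J)_{hG_J}\to\B G_J\to\B Q'$, which is a uniform equivalence by Corollary \ref{cor:stab}(3).

\textbf{4.} \emph{Conclusion.}
If $|S'|\leq1$, then $E=\Eal$ and $Z(\bd')=\B Q'$, so we are done. Otherwise $G$ is transitive on the non-empty set of active points. Thus $\Esing_{hG}\simeq(\Delta S')_{hG_u}$, and likewise for the $1$-skeleta. By Corollary \ref{cor:stab}(2) and Lemma \ref{lem:formal}(3),(4), the maps
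\[
\Esing_{hG}\to(\Delta S')_{h\Gamma'}\qquad\text{and}\qquad(\Eal\cap\Esing)_{hG}\to A(\bd')
\]
are uniform equivalences. Step 3 and Lemma \ref{lem:formal}(1) finish the proof.
\end{proof}

\section{Gluing groups}\label{s:glue}

To iterate our constructions we apply them to diagrams. Let $\cP=\{0<1\}^m$ with $m\geq0$. A \emph{cube of groups} is an increasing family $(Q_p)_{p\in\cP}$ of subgroups of a countable group. Omitting the subscript refers to the largest element of $\cP$.

\begin{defn}
An infinite transitive $Q$-set is \emph{neutral} if there are finitely many orbits of pairs, any two points are interchanged by an element of $Q$, and the pointwise stabilisers of one or two points are uniformly acyclic. A cube $(Q_p)$ is \emph{good} if there is an increasing family of subsets $\Omega_p$ of a countable $Q$-set such that $\Omega_p$ is a neutral $Q_p$-set. A $\cP$-diagram $X$ of simplicial sets is \emph{realisable} if $X_p\sim\B Q_p$, naturally in $p$, for a good cube $(Q_p)$.
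\end{defn}

\begin{lem}\label{lem:cube}
Let $\bd_p=(Q_p,\Gamma_p,S_p)$ be an increasing family of subdata, and suppose that $Z(\bd_p)\sim X_p$ for a diagram $X$ of countable simplicial sets. Then $G_p=G(\bd_p)\cap\fM$ is a cube of groups with $\B G_p\sim X_p$. It is good if $(Q_p)$ is good or trivial.
\end{lem}
\begin{proof}
The first assertion follows from Theorem \ref{thm:tree} and Lemmas \ref{lem:countable} and \ref{lem:mono}. For the second, let $\Omega_p$ witness that $(Q_p)$ is good, or be a point if $Q$ is trivial. Let $G(\bd_p)$ act on the pairs $(x,\omega)$, with $x\in D_p$ regular and $\omega\in\Omega_p$, by $g(x,\omega)=(gx,g_x\omega)$.

By Lemma \ref{lem:trans}, this action is transitive, and any set of one or two regular points can be moved to a fixed subset of $J$ of the same size. The setwise stabiliser of this subset maps onto $Q_p\times\bZ/2$, by the common gauge and the effect on orientation. The kernel is uniformly acyclic by Proposition \ref{prop:N}. Hence the conditions on orbits of pairs, interchanges and stabilisers follow from the corresponding conditions for $\Omega_p$. They pass to $G_p$ by elementarity and Lemma \ref{lem:countable}.
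\end{proof}

\begin{lem}\label{lem:edges}
Let $\Gamma$ act on $S$ with finitely many orbits of pairs. Suppose that any two points in the same orbit can be interchanged, and that the pointwise stabiliser of any two distinct points is uniformly acyclic. Put $A=(\Delta^{(1)}S)_{h\Gamma}$.
\begin{enumerate}
\item If $S=\Gamma s$, then $\B\Gamma_s\to A$ is a uniform equivalence.
\item If $S=\Gamma s_0\sqcup\Gamma s_1$ and $\Gamma$ is transitive on $\Gamma s_0\times\Gamma s_1$, then $\B\Gamma_{s_0}\cup\Delta[1]\cup\B\Gamma_{s_1}\to A$ is a uniform equivalence. Here the interval $\Delta[1]$ joins the base points and maps to $[1,1;s_0,s_1]$.
\end{enumerate}
\end{lem}
\begin{proof}
We obtain $A$ from $S_{h\Gamma}$ by attaching one piece for each orbit of two-element sets $e$. The piece is homotopy equivalent to the classifying space of the setwise stabiliser of $e$, so it is uniformly acyclic. If the points of $e$ can be interchanged, the piece is attached along a single uniformly acyclic subspace, which changes neither cohomology theory. Otherwise it is attached along two disjoint uniformly acyclic subspaces, and so has the effect of an interval.
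\end{proof}

\subsection{A substitute for HNN extensions.}

\begin{prop}\label{prop:HNN}
Let $(H_p)$ and $(Q_p)$ be cubes of groups, and let $\phi_0,\phi_1\colon H\to Q$ be homomorphisms with $\phi_i(H_p)\leq Q_p$. There is a cube $(G_p)$, which is good if $(Q_p)$ is good, such that
\[
\B G_p\sim\Cyl\bigl(\B Q_p\xleftarrow{(\phi_0,\phi_1)}\B H_p\vee\B H_p\xrightarrow{(\mathrm{id},\mathrm{id})}\B H_p\bigr).
\]
\end{prop}
\begin{proof}
The tree of the datum $(H,1,\{0,1\})$, with $t=1$, is a single line. Let $\tilde H$ be its group of orientation-preserving automorphisms. Let $\theta\colon\tilde H\to H$ be the surjection of Corollary \ref{cor:stab}(3), and put $\tilde H_p=\theta^{-1}(H_p)$.

Let $L_p$ be the set of points $x$ whose colour has the form $(\chi(x),0,1)$ with $\chi(x)\in H_p$. Then $\chi(gx)=\theta(g)\chi(x)$. By Lemma \ref{lem:trans}(2) and Corollary \ref{cor:stab}(2), the group $\tilde H_p$ acts transitively on $L_p$ with uniformly acyclic stabilisers.

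Let $S_p$ be the $\mathbb F_2$-vector space with basis $L_p$, and let $\epsilon(w)\in\{0,1\}$ be the sum of the coordinates of $w$. Let $U_p$ be the group of permutations of $S$ generated by the maps
\[
w\mapsto w+v\qquad\text{and}\qquad w\mapsto w+w(x)v.
\]
Here $v\in S_p$ has $\epsilon(v)=0$, and in the second case $x\in L_p$ and $v$ is supported strictly to the left of $x$. Finitely many generators involve finitely many coordinates, so $U_p$ is locally finite. Put $\Gamma_p=U_p\rtimes\tilde H_p$, and extend $\theta$ trivially over $U_p$. The group $\Gamma$ acts faithfully on $S$, since $\tilde H$ acts faithfully and is torsion-free.

For $w\neq w'$, let $\lambda(w,w')$ be the rightmost point of the support of $w+w'$. The group $U_p$ preserves $\epsilon$ and $\lambda$, and it has two orbits on $S_p$, distinguished by $\epsilon$. Its orbits on ordered pairs of distinct points of $S_p$ are classified by $\epsilon(w)$, $\epsilon(w')$ and $\lambda(w,w')$. Indeed, if two pairs have the same invariants, a generator of the second kind matches their differences, and a translation then matches the pairs.

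Consequently, $\Gamma_p$ and its point stabilisers map onto $\tilde H_p$ with locally finite kernel. Thus $\theta$ restricts to a uniform equivalence from each of them to $H_p$. The stabiliser of $(w,w')$ maps, with locally finite kernel, onto the stabiliser of $\lambda(w,w')$ in $\tilde H_p$, so it is uniformly acyclic. Points with the same value of $\epsilon$ are interchanged by a translation. Hence Lemma \ref{lem:edges}(2) applies, with $s_0=0$ and with $s_1$ a basis vector such that $\chi(s_1)=1$.

For $w\neq w'$, write $f=\chi(\lambda(w,w'))\in H$ and define
\[
\rho_w=\phi_{\epsilon(w)}\circ\theta,\qquad t(w,w')=\phi_{\epsilon(w)}(f)\,\phi_{\epsilon(w')}(f)^{-1}.
\]
An element $\gamma$ replaces $f$ by $\theta(\gamma)f$, so \eqref{eq:t} holds. We obtain an increasing family of subdata $\bd_p=(Q_p,\Gamma_p,S_p)$, and
\[
Z(\bd_p)\sim\Cyl\bigl(\B Q_p\leftarrow\B(\Gamma_p)_{s_0}\cup\Delta[1]\cup\B(\Gamma_p)_{s_1}\to\B\Gamma_p\bigr).
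\]
Both arrows collapse the interval, because $t(s_0,s_1)=1$. On $\B(\Gamma_p)_{s_i}$ the left arrow is induced by $\phi_i\circ\theta$. So $\theta$ induces a natural uniform equivalence from this cylinder to the one in the statement. Now apply Lemma \ref{lem:cube}.
\end{proof}

\begin{cor}\label{cor:MV}
Theorem \ref{Bthm} holds. Moreover, for countable groups $H\leq Q$ there is a countable group $G$ with $\B G\sim\B Q/\B H$.
\end{cor}
\begin{proof}
Take $m=0$ in Proposition \ref{prop:HNN}. Cancelling the diagonal copy of the cohomology of $H$ in the Mayer--Vietoris sequence of the cylinder gives the sequence in Theorem \ref{Bthm}.

Now let $\phi_0$ be an inclusion and let $\phi_1$ be trivial. The cylinder contains the corresponding cylinder for $Q=H$, which is uniformly acyclic by the same sequence. Collapsing it gives $\B Q/\B H$.
\end{proof}

\subsection{A substitute for amalgams.}

\begin{prop}\label{prop:push}
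If a diagram $X$ on $\cP\times\{0<1\}^2$ is realisable, then so is the $\cP$-diagram $\Cyl(X_{p,10}\leftarrow X_{p,00}\to X_{p,01})$.
\end{prop}
\begin{proof}
Take a good cube realising $X$. Denote its groups at $(p,00)$, $(p,10)$ and $(p,01)$ by $H_p$, $Q^0_p$ and $Q^1_p$, and let $\Omega^1_p$ be the given neutral $Q^1_p$-set. We must realise $\B Q^0_p\cup_{\B H_p}\B Q^1_p$.

We first realise the wedge. Consider the subdata $\bd_p=(Q^0_p,Q^1_p,\Omega^1_p)$ with $\rho$ and $t$ trivial, and let $(W_p)$ be the good cube given by Lemma \ref{lem:cube}. Choose a regular point $o\in J$, and a point $u\in J$ that is active for the smallest $p$. Let $W^0_p$ and $W^1_p$ be their stabilisers in $W_p$. By Corollary \ref{cor:stab} and Lemma \ref{lem:countable}, the gauges give surjections $W_p^i\to Q^i_p$ with uniformly acyclic kernels.

By Lemma \ref{lem:edges}(1), the space $A(\bd_p)$ is uniformly acyclic. So, in the proof of Theorem \ref{thm:tree}, the two parts $\Eal_{hG}$ and $\Esing_{hG}$ have uniformly acyclic intersection. They are uniformly equivalent, over $\B G$, to $\B G_o$ and $\B G_u$ respectively; for the first, use step 3 and Corollary \ref{cor:stab}(1). By Mayer--Vietoris and Lemma \ref{lem:countable},
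\begin{equation}\label{eq:wedge}
\B W^0_p\vee\B W^1_p\to\B W_p
\end{equation}
is a uniform equivalence.

Let $\hat H_p\leq W^0_p\times W^1_p$ consist of the pairs $(a,b)$ with $a_o=b_u\in H_p$. It maps onto $H_p$ with uniformly acyclic kernel. Apply Proposition \ref{prop:HNN} to the two projections $\hat H_p\to W_p$. Using \eqref{eq:wedge}, we obtain a good cube $(G_p)$ with
\begin{align*}
\B G_p&\sim\Cyl\bigl(\B W_p^0\vee\B W_p^1\leftarrow\B\hat H_p\vee\B\hat H_p\to\B\hat H_p\bigr)\\
&\sim\Cyl\bigl(\B Q_p^0\vee\B Q_p^1\leftarrow\B H_p\vee\B H_p\to\B H_p\bigr).
\end{align*}
In the last diagram the left arrow is injective, and the pushout is $\B Q^0_p\cup_{\B H_p}\B Q^1_p$.
\end{proof}

\subsection{Realising finite complexes.}
For a simplicial complex $K$, let $\bar K=K/K^{(1)}$ be the quotient by its $1$-skeleton, taken in simplicial sets. If $K$ is empty, $\bar K$ is a point.

\begin{lem}\label{lem:induct}
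Let $V$ be a finite set and let $\sigma_1,\dots,\sigma_k$ be increasing functions from $\cP$ to the subsets of $V$. Put $K_p=\bigcup_i\Delta\sigma_i(p)$. Then the diagram $p\mapsto\bar K_p$ is realisable.
\end{lem}
\begin{proof}
We use induction on $k$, for all $\cP$ at once. If $k=1$, then $\bar K_p=Z(1,1,\sigma_1(p))$, and Lemma \ref{lem:cube} applies.

If $k>1$, extend each $\sigma_i$ with $i<k$ to $\cP\times\{0<1\}^2$ by
\[
(p,00)\mapsto\sigma_i(p)\cap\sigma_k(p),\qquad(p,10)\mapsto\sigma_i(p),\qquad(p,01)\mapsto\sigma_k(p),\qquad(p,11)\mapsto V.
\]
By induction, the diagram associated to these $k-1$ functions is realisable. We have $K_{p,10}\cup K_{p,01}=K_p$ and $K_{p,10}\cap K_{p,01}=K_{p,00}$. Thus $\bar K_p$ is the pushout of the injections $\bar K_{p,10}\leftarrow\bar K_{p,00}\to\bar K_{p,01}$, and Proposition \ref{prop:push} applies.
\end{proof}

\begin{thm}[Theorem \ref{A}]\label{thm:KT}
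For a finite connected simplicial complex $K$, there is a countable group $G$ with $\B G\sim K$ if and only if $\HH^1(K)=0$. For such a group, the comparison map is an isomorphism and $\HH^*(G)\cong\HH^*(K)$ as graded algebras.
\end{thm}
\begin{proof}
The comparison map of $K$ is an isomorphism, so the last assertion follows from naturality. Since $\HH^1_b(G)=0$ for every group, the condition on $K$ is necessary.

Suppose that $\HH^1(K)=0$. Choose triangles of $K$ whose boundaries form a basis of the space of rational $1$-cycles of the graph $K^{(1)}$, and let $K_0$ be their union with $K^{(1)}$. Then $K_0$ is rationally acyclic. Hence $K\to K/K_0=\bar K/\bar K_0$ is a rational homology equivalence. Both sides are finite in each degree, so it is a uniform equivalence.

By Lemma \ref{lem:induct} with $\cP=\{0<1\}$, the inclusion $\bar K_0\subseteq\bar K$ is realised by countable groups $H\leq Q$. Corollary \ref{cor:MV} gives a countable group $G$ with $\B G\sim\B Q/\B H\sim\bar K/\bar K_0\sim K$.
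\end{proof}

\section{Passing to finitely generated simple groups}\label{s:simple}

Fix countable groups $Q$ and $\Lambda$. We first make $Q$ act as the holonomy of a tree without changing its bounded cohomology. We then enlarge the resulting group by elements that locally belong to it.

\subsection{A tree with full holonomy.}
We use singular points of several \emph{types} $a\in Q\sqcup\{\infty\}$, each with its own datum $(Q,\Gamma_a,S_a)$.
\begin{itemize}
\item For $a\in Q$, take the datum in the proof of Proposition \ref{prop:HNN}, with $H=\bZ$, $\phi_0(n)=a^n$ and $\phi_1$ trivial. The pair $(\Gamma_a,S_a)$ does not depend on $a$.
\item For $a=\infty$, choose a countably infinite binate group $M\geq\Lambda$. Let $S_\infty=M$, let $\Gamma_\infty$ be generated by the left translations and the finitary permutations of $M$, and let $\rho$ and $t$ be trivial. This action is $2$-transitive. The pointwise stabiliser of a set of at most two points maps onto $M$ with locally finite kernel, so it is uniformly acyclic.
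\end{itemize}

Build $D$ as in \S\ref{s:trees}, with colours $*$ and $(a,q,s,s')$ for $s\neq s'$ in $S_a$. Let $G$ be the group of all type-preserving automorphisms. The arguments of \S\ref{s:trees} apply with the type carried along as an extra entry of each colour, and with one piece attached to $\B Q$ for each type. The only new point is that step 4 of Theorem \ref{thm:tree} now involves infinitely many orbits of singular points. The kernels of the maps $G_u\to\Gamma_a$ are all isomorphic, by Lemma \ref{lem:regions}, so Lemma \ref{lem:formal}(4) still applies.

The piece of type $\infty$ has no effect, by Lemma \ref{lem:edges}(1). Hence $\B G\sim Z$, where $Z$ is obtained from $\B Q$ by attaching, for each $a\in Q$, a copy of the mapping cylinder of $\B\bZ\vee\B\bZ\to\B\bZ$. This map is a bounded equivalence because $\bZ$ is amenable. So $\B Q\to Z$ is a bounded equivalence. Since $Z$ is countable, Lemma \ref{lem:countable} gives an isomorphism of algebras
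\begin{equation}\label{eq:G0}
\HH^*_b(G_0)\cong\HH^*_b(Q),\qquad\text{where } G_0=G\cap\fM.
\end{equation}

Identifying all branches at a point of type $\infty$ by isomorphisms with twist $1$ gives an embedding $\Gamma_\infty\to G$. We take it to lie in $\fM$, so that $\Lambda\leq G_0$.

The group $G$ acts faithfully on $D$. Indeed, an element fixing every point has trivial gauges at singular points, since each $\Gamma_a$ is faithful on $S_a$, and then also at regular points, by \eqref{eq:aut}.

A \emph{half-tree} is a branch $C$ at a regular point, and $C^{\mathrm{op}}$ denotes the other branch at that point. Two half-trees are \emph{apart} if they are disjoint and have different roots. By Lemma \ref{lem:regions}, the group $N(C^{\mathrm{op}})$ is transitive on the half-trees that are apart from $C$.

\begin{lem}\label{lem:gen}
The groups $N(C)$, for half-trees $C$, generate $G$. Moreover, for each $C$ there is $g_0\in G$ with $G=\langle N(C),g_0\rangle$.
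\end{lem}
\begin{proof}
Let $G^+$ be the subgroup generated by all the $N(C)$. Let $G$ act on pairs $(C,k)$, with $k\in Q$, by $g(C,k)=(gC,g_xk)$, where $x$ is the root of $C$. The stabiliser of $(C,k)$ is $N(C)\times N(C^{\mathrm{op}})$. It therefore suffices to show that $G^+$ is transitive on such pairs.

Let $C_1,C_2$ be apart, with roots $x_1,x_2$. Choose $u\in(x_1,x_2)$ of type $\infty$ and a regular point $z$ in a third branch at $u$. Some element supported in a half-tree rooted at $z$ takes $C_1$ to $C_2$. Its gauge at $x_1$ is $h(z,x_2)^{-1}h(z,x_1)$, which equals $h(x_2,x_1)$ because $t_u=1$. So $(C_1,k)$ and $(C_2,h(x_2,x_1)k)$ lie in one $G^+$-orbit.

For any half-trees $C$ and $C'$, there are half-trees strictly inside $C^{\mathrm{op}}$ and $C'^{\mathrm{op}}$ that are apart from each other. Hence $G^+$ is transitive on half-trees.

Now let $a\in Q$. In $S_a$, take basis vectors $y,y'$ with $\chi(y)=0$ and $\chi(y')=1$ in $\bZ$. Put $s_1=0$, $s_2=y$ and $s_3=y+y'$. Then $t(s_1,s_3)\,t(s_3,s_2)\,t(s_2,s_1)=a$. Given $C_1$, density of arc colours provides $u\in C_1^{\mathrm{op}}$ of type $a$ with $h(x_1,u)=1$ and $\pi_u(x_1)=s_1$. Choose half-trees $C_2,C_3$ inside the branches at $u$ labelled $s_2,s_3$. By \eqref{eq:h}, the moves $C_1\to C_2\to C_3\to C_1$ take $(C_1,k)$ to $(C_1,ak)$. Thus $G^+=G$.

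For the second assertion, put $C_1=C^{\mathrm{op}}$, and choose $g_0$ so that $C_2=g_0C_1$ is apart from $C_1$. The group $G'=\langle N(C),g_0\rangle$ contains both groups $N(C_j^{\mathrm{op}})$. For any half-tree $R$, there is a half-tree $R_1\subseteq R^{\mathrm{op}}$ that is apart from some $C_j$. It lies in the $N(C_j^{\mathrm{op}})$-orbit of $C_{3-j}$. Hence $N(R)\leq N(R_1^{\mathrm{op}})\leq G'$.
\end{proof}

\subsection{Local enlargements.}
A \emph{neighbourhood} of $x\in D$ is the complement of finitely many half-trees, none of which contains $x$ or is rooted at $x$. There are countably many neighbourhoods, so they all belong to $\fM$. Let $\hat G_0\leq G$ be the group of elements that agree with some element of $G_0$ on a neighbourhood of each point.

\begin{lem}\label{lem:local}
If $G_0\leq P\leq\hat G_0$, then the inclusion $G_0\to P$ is a bounded equivalence.
\end{lem}
\begin{proof}
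We compare the two actions on $\Delta D$. Take a simplex, and let $F$ be the finite set consisting of its vertices and their medians. The stabiliser of the simplex in $P$ is the pointwise stabiliser $P_F$. Let $P_{(F)}$ be its normal subgroup of elements that are trivial on a neighbourhood of each point of $F$. Use the same notation for $G_0$.

An element $g\in P$ agrees, on neighbourhoods of the points of $F$, with finitely many elements of $G_0$. The existence of an element of $G$ with these restrictions is a statement with parameters in $\fM$. So a single element of $G_0$ agrees with $g$ near all of $F$. It follows that $P$ and $G_0$ have the same orbits of simplices, and that $P_F/P_{(F)}=(G_0)_F/(G_0)_{(F)}$.

The set $D\smallsetminus F$ is a disjoint union of tubes and branches. A finitely generated subgroup of $P_{(F)}$ is supported in finitely many of them, and within each in a smaller tube or half-tree bounded by regular points. As in the proof of Proposition \ref{prop:N}, there is $\tau\in G$, trivial near $F$, whose positive powers move the union of these smaller sets off itself. By elementarity we may take $\tau\in G_0$.

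Thus all the groups $P_{(F)}$ and $(G_0)_{(F)}$ have commuting $\bZ$-conjugates. Their direct sum does too, so it is boundedly acyclic, and each of them is a retract of it. By Lemma \ref{lem:formal}(4), the spaces $\bigsqcup\B(G_0)_F$ and $\bigsqcup\B P_F$, taken over the orbits of $n$-simplices, both map to $\bigsqcup\B(P_F/P_{(F)})$ by bounded equivalences. By Lemma \ref{lem:formal}(3), the map $(\Delta D)_{hG_0}\to(\Delta D)_{hP}$ is a bounded equivalence. Since $\Delta D$ is contractible, the lemma follows.
\end{proof}

The next proof uses a version of the embedding trick of Neumann--Neumann \cite{NN}, and Higman's double commutator argument \cite{Higman}.

\begin{thm}[Theorem \ref{C}]\label{thm:simple}
There is a simple group $P$, generated by five elements, with $G_0\leq P\leq\hat G_0$. It contains $\Lambda$, and $\HH^*_b(P)\cong\HH^*_b(Q)$ as graded algebras.
\end{thm}
\begin{proof}
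Choose a half-tree $C^+$ disjoint from $J$ and a smaller half-tree $C$ rooted in $C^+$. Choose $g_0$ as in Lemma \ref{lem:gen}. As in the proof of Proposition \ref{prop:N}, choose $\tau\in N(C^+)$ such that the sets $\tau^kC$, for $k\geq0$, are pairwise disjoint. For $g\in N(C)$, put $\psi(g)=\prod_{k\geq1}\tau^kg\tau^{-k}\in N(C^+)$, so that
\begin{equation}\label{eq:comm}
g=\tau^{-1}\psi(g)\,\tau\,\psi(g)^{-1}.
\end{equation}
The line $J$ is isomorphic to the concatenation of $\bZ$ copies of itself. So some $\sigma\in G$ preserves $J$ and has all its forward orbits on $J$ tending to the right end. We take $g_0$, $\tau$ and $\sigma$ in $G_0$. By elementarity, $G_0=\langle G_0\cap N(C),g_0\rangle$, and $\psi$ maps $G_0\cap N(C)$ into $G_0$.

Enumerate $G_0\cap N(C)$ as $g_1,g_2,\ldots$. The half-trees $\sigma^kC^+$ are pairwise disjoint, so we may define
\[
f=\prod_{k\geq1}\sigma^k\psi(g_k)\sigma^{-k}\in G,\qquad P=\langle G_0,\,fG_0f^{-1}\rangle .
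\]
Every point has a neighbourhood meeting only finitely many of the $\sigma^kC^+$. Hence $f\in\hat G_0$ and $P\leq\hat G_0$. The last sentence of the theorem now follows from \eqref{eq:G0} and Lemma \ref{lem:local}.

\textbf{1.} \emph{Finite generation.}
The element $f$ commutes with $N(C^+)$. Thus $fG_0f^{-1}=\langle G_0\cap N(C),fg_0f^{-1}\rangle$. The element $\sigma^{-k}f\sigma^k$ agrees with $\psi(g_k)$ on $C^+$, so we may substitute it for $\psi(g_k)$ in \eqref{eq:comm}. Writing $\bar\sigma=f\sigma f^{-1}$, we obtain
\[
g_k=\tau^{-1}\,\sigma^{-k}\bar\sigma^{k}\,\tau\,\bar\sigma^{-k}\sigma^k\qquad(k\geq1).
\]
Hence $P$ is generated by $\tau$, $\sigma$, $\bar\sigma$, $g_0$ and $fg_0f^{-1}$.

\textbf{2.} \emph{Simplicity.}
We claim that every non-trivial subgroup $K\leq G$ normalised by $G_0$ contains $G_0$. A non-trivial element $g\in K$ moves some singular point $u$. A branch at $u$ containing neither $gu$ nor $g^{-1}u$ is moved off itself, and so is any half-tree inside it. Since $G_0$ is transitive on half-trees, we may assume that $gC^+\cap C^+=\emptyset$.

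For $a,b\in G_0\cap N(C^+)$ we then have $[a,b]=[[a,g],b]\in K$. By \eqref{eq:comm}, the group $K$ contains $G_0\cap N(C)$, and hence $G_0\cap N(R)$ for every half-tree $R$. These subgroups generate $G_0$, by Lemma \ref{lem:gen} and elementarity. This proves the claim.

If $K$ is a non-trivial normal subgroup of $P$, the claim applies to both $K$ and $f^{-1}Kf$. So $K$ contains $G_0$ and $fG_0f^{-1}$, and therefore $K=P$.
\end{proof}

\end{document}
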